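\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\dd{\mathrm{d}}
\def\gh{\hat g}
\def\scri{\mathscr{I}}
\def\K{\mathfrak{K}}
\def\Sf{\mathfrak{S}}
\def\T{\mathfrak{T}}
\def\U{\mathbf{U}}
\def\Sc{\mathrm{R}}
\def\uu{\mathfrak{u}}
\def\Riem{\mathrm{Riem}}
\def\Real{\operatorname{Re}}

\begin{document}

\title[Generically sharp decay for the vacuum equations]{Generically sharp decay for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

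\begin{abstract}
We determine the late-time decay rate of dispersive solutions to the Einstein vacuum equations, with no symmetry assumption. The initial data agree with Kerr data outside a compact set. They are either small, or of any size provided that their development has a regular timelike infinity. For an open and dense set of such data, we prove that the curvature decays exactly like $\tau^{-7}$ along every timelike geodesic, and that the radiation field of the curvature decays exactly like $u^{-6}$. The exceptional data have codimension at least seven.

As an application, the Bondi mass generically decays exactly like $u^{-9}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
This article concerns the late-time behavior of solutions to the Einstein vacuum equations
\begin{equation}\label{eq:EVE}
\mathrm{Ric}(g)=0,
\end{equation}
with smooth initial data $D=(\bar g,\bar k)$ on $\R^3$. Tails of waves are usually measured on compactly supported data, so that they come from the evolution and not from the data. For \eqref{eq:EVE}, the positive mass theorem rules out such data, and their role is played by data with a Kerr end \cite{CD03,CS}.

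Let $g_\lambda$, $\lambda=(M,\mathbf a,\mathbf v,\mathbf c)$, be the Kerr metric with mass $M\ge0$, specific angular momentum $\mathbf a$, velocity $\mathbf v$ and center $\mathbf c$, written in outgoing Kerr--Schild coordinates $(t,y)$; see Section \ref{SS:nota}.

\begin{definition}
We denote by $\K_R$ the set of smooth solutions to the vacuum constraints on $\R^3$ which coincide, for $|y|\ge R$, with the data induced by some $g_\lambda$ on $\{t=0\}$. Convergence in $\K_R$ means convergence of $\lambda$ together with convergence in $C^\infty(\overline{B}_{2R})$. A subset of $\K=\bigcup_R\K_R$ is open if its intersection with each $\K_R$ is open.
\end{definition}

We call $D\in\K$ \emph{dispersive} if its future development has a smooth conformal extension $\gh=\Omega^2g$ in which null infinity is the past light cone of a regular point $i^+$; see Definition \ref{def:disp}. Let $\Sf$ be the set of dispersive data with $M>0$. Data with $M=0$ are slices of Minkowski space.

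Denote by $\nabla$ the connection of $\gh$ and by $d=\Omega^{-1}\mathrm{Weyl}(\gh)$ the rescaled Weyl tensor. We normalize $\Omega$ by $\nabla^2\Omega=-2\gh$ at $i^+$, and define the \emph{tail tensor}
\begin{equation}\label{eq:tail}
\T_V:=(\nabla_Vd)(i^+),\qquad V\in T_{i^+}.
\end{equation}

\begin{theorem}\label{thm:main}
The set $\Sf$ is open in $\K$ and contains all sufficiently small data with $M>0$. For every $D\in\Sf$ we have $d(i^+)=0$, and the following statements hold.
\begin{description}
\item[(i) Asymptotic behavior along timelike geodesics]
Every timelike geodesic is future complete. Let $\tau$ be its proper time and $(E_\alpha)$ a parallel orthonormal frame whose first vector $E_0$ is the tangent. Then there is an orthonormal frame $(e_\alpha)$ at $i^+$, with $V=e_0$ future timelike, such that
\[
\lim_{\tau\to+\infty}\tau^7\,\Riem(E_\alpha,E_\beta,E_\gamma,E_\delta)=-\T_V(e_\alpha,e_\beta,e_\gamma,e_\delta).
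\]
\item[(ii) Asymptotic behavior along null infinity]
In every Bondi frame, the radiation field of the curvature satisfies, uniformly in $\omega\in\Sp$,
\[
\lim_{u\to+\infty}u^6\,\Psi_4^0(u,\omega)=\mathfrak c(\omega):=-\tfrac1{16}\T_{k_\omega}(k_\omega,\bar m_\omega,k_\omega,\bar m_\omega).
\]
Here $k_\omega=(1,\omega)$ and $m_\omega$ are the standard null vectors of a frame at $i^+$ adapted to the Bondi frame.
\item[(iii) Uniform asymptotic behavior]
Let $X$ be normal coordinates centered at $i^+$ and $(e_\alpha)$ a smooth $\gh$-orthonormal frame. In the physical part of a neighborhood of $i^+$, the components of the curvature of $g$ in the $g$-orthonormal frame $(\Omega e_\alpha)$ are
\[
\Riem=\Omega^3\big(\T_X+O(|X|^2)\big).
\]
\end{description}
Moreover, the set
\[
\Sf_*:=\{D\in\Sf:\ \T_V\ne0\ \text{ for every causal }V\ne0\}
\]
is open and dense in $\Sf$. For $D\in\Sf_*$ all three rates are attained: the limit in {\rm(i)} is a nonzero tensor for every geodesic, $\mathfrak c\not\equiv0$ in {\rm(ii)}, and $|\Riem|\simeq\Omega^3|X|$ in {\rm(iii)}.
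\end{theorem}

Density follows from the next result, which says that the exceptional data have codimension at least seven.

\begin{theorem}\label{thm:codim}
Let $D\in\Sf$ and $R_0>0$. There exist $R$ and a smooth family $D_p\in\Sf\cap\K_R$, defined for $p$ near $0\in\R^{10}$, such that $D_0=D$, $D_p=D$ on $B_{R_0}$, and the set $\{p:D_p\notin\Sf_*\}$ has Hausdorff dimension at most $3$.
\end{theorem}

\begin{remark}
Smallness means that $M+\|(\bar g-\delta,\bar k)\|_{C^N(B_{2R})}<\epsilon$, where $N$ is a fixed integer and $\epsilon$ depends on $R$ and on a compact set containing $(\mathbf a,\mathbf v,\mathbf c)$. It is used only to ensure that the data are dispersive. The choice of Kerr--Schild slices is a convenience: far out, a Boyer--Lindquist slice can be deformed into one of them inside the Kerr region.
\end{remark}

\begin{remark}
The openness of $\Sf$ and the identity $d(i^+)=0$ are consequences of known results, recalled in Propositions \ref{prop:stab} and \ref{prop:NP}. The main contribution of this article is the lower bound, that is, the density of $\Sf_*$ and Theorem \ref{thm:codim}.
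\end{remark}

\subsection{Application to the decay of the Bondi mass}
The energy that has not yet been radiated at retarded time $u$ is the Bondi mass $M_B(u)$.

\begin{theorem}[Generic decay of the Bondi mass]\label{thm:mass}
For $D\in\Sf$ and every Bondi frame,
\[
\lim_{u\to+\infty}u^9M_B(u)=\frac1{900\pi}\int_{\Sp}|\mathfrak c(\omega)|^2\,\dd\omega .
\]
The limit is positive for $D\in\Sf_*$.
\end{theorem}

\subsection{Relation to the wave gauge and to weak null models}
Dong--Ma--Ma--Yuan \cite{DMMY} proved generically sharp decay for the system $-\Box\phi=(\partial_t\psi)^2$, $-\Box\psi=Q_0(\phi,\phi)$, which models \eqref{eq:EVE} in a wave gauge. There $\phi$, the analogue of a metric component, decays like $t^{-1}$ in the interior. A term of the same size appears in Lindblad's asymptotics for the metric in wave coordinates \cite{Lindblad}.

Theorem \ref{thm:main} answers the question of generic decay for \eqref{eq:EVE} itself, in terms that do not depend on a gauge. The answer differs from what the model suggests. A perturbation of size $t^{-1}$, varying on the scale $t$, has second derivatives of size $t^{-3}$. The curvature is smaller than this by four powers of $t$, and generically by no more.

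\subsection{Relevant literature}
The stability of Minkowski space was proved by Friedrich \cite{Fr86} for hyperboloidal data and by Christodoulou--Klainerman \cite{CK} for asymptotically flat data. For wave coordinates see \cite{LR,Lindblad,HV}. Chru\'sciel--Delay \cite{CD02} combined gluing with Friedrich's theorem to construct nontrivial asymptotically simple solutions. Newman--Penrose \cite{NP} and Friedrich--Schmidt \cite{FS} related the value $d(i^+)$ to the Newman--Penrose constants.

The rate $t^{-7}$ is the one that Price \cite{Price} predicted for linearized gravitational perturbations of a black hole. For linear equations on stationary black holes, sharp asymptotics are proved in \cite{AAG,Hintz,MZ,Millet}. On dynamical backgrounds and for nonlinear equations, tails are often slower than Price's law. This was observed by Bizo\'n--Rostworowski \cite{BR}, and proved by Luk--Oh \cite{LO24} and Gajic--Kehrberger \cite{GK}. For a quasilinear weak null equation see \cite{LOY}.

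On this basis Luk--Oh \cite{LO24} suggested the rate $t^{-6}$ for generic vacuum black holes. Luk--Oh--Warnick \cite{LOW} raised the same conjecture for the curvature of strongly asymptotically flat perturbations of Minkowski space. Theorem \ref{thm:main} shows that the generic rate is $t^{-7}$ when the data have a Kerr end. This does not conflict with the rate $t^{-6}$ in larger classes of data, where the Newman--Penrose constants need not vanish.

Recently Rostworowski \cite{Ro} studied vacuum tails by a perturbation expansion around Minkowski space in axial symmetry, and found that the second-order tails vanish; see also \cite{Mim}. To our knowledge, the generic decay rate of dispersive vacuum solutions with a Kerr end had not been established rigorously, even for small data.

\subsection{Major difficulties and key ideas}
The tensor $\T$ vanishes in the linear theory on Minkowski space, by the Huygens principle. Unlike $d(i^+)$, it is not a conserved quantity, so it depends on the whole nonlinear evolution. In addition, the data must satisfy the constraints, and for large data we know nothing quantitative about the solution outside its Kerr region. We therefore do not compute $\T$. We compute its first variation in well chosen directions.

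We place an outgoing quadrupole wave in the Kerr region, at distance $\mu^{-1}\gg1$. The mass $M$ scatters a part of it inwards. Perturbing by a distant outgoing wave is an idea that Luk--Oh \cite{LO19} used in spherical symmetry. Here the wave is built from a Hertz potential, so the linearized constraints hold automatically, and the scattered part is found from the Teukolsky equation.

The scattered wave then crosses the part of the spacetime that is not Kerr. In the conformal picture it is a layer of width $\mu$ along null infinity, which focuses at $i^+$. The key fact is that $\delta(\Omega)$ is an exact fundamental solution of the conformal wave operator with pole at $i^+$. This gives a Kirchhoff formula whose main term involves only the Kerr region and has size $M\mu^{-5}$. The rest of the spacetime enters through an error, which an energy estimate bounds by $O(\mu^{-9/2})$. Finally, the main term is a Gram matrix with a weight of one sign, so it is invertible in every causal direction.

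\subsection{Organization}
Section \ref{sec:prelim} sets up the conformal framework and proves the Kirchhoff formula. Section \ref{sec:decay} proves parts (i)--(iii) of Theorem \ref{thm:main}. Section \ref{sec:generic} proves genericity and Theorem \ref{thm:codim}, and Section \ref{sec:mass} proves Theorem \ref{thm:mass}.

\section{Preliminaries and stability of dispersive solutions}\label{sec:prelim}

\subsection{Notation and conventions}\label{SS:nota}
The signature is $(-,+,+,+)$. The operators $\nabla$, $\Box$ and the full contraction $\langle\cdot,\cdot\rangle$ refer to $\gh$. Norms are taken with an auxiliary Riemannian metric.

In outgoing coordinates $(u,r,\theta,\varphi)$, the Kerr metric at rest is
\begin{align*}
g={}&-\dd u^2-2\,\dd u\,\dd r+2a\sin^2\theta\,\dd r\,\dd\varphi+(r^2+a^2\cos^2\theta)\,\dd\theta^2\\
&+(r^2+a^2)\sin^2\theta\,\dd\varphi^2+\frac{2Mr}{r^2+a^2\cos^2\theta}(\dd u-a\sin^2\theta\,\dd\varphi)^2 .
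\end{align*}
The part that does not contain $M$ is the Minkowski metric $\eta$, with Cartesian coordinates $t'=u+r$, $y_1'+iy_2'=(r-ia)e^{i\varphi}\sin\theta$ and $y_3'=r\cos\theta$. Poincar\'e transformations to coordinates $(t,y)$ produce the smooth family
\begin{equation}\label{eq:KS}
g_\lambda=\eta+M\kappa_{\mathbf a,\mathbf v,\mathbf c},\qquad |\mathbf v|<1 .
\end{equation}
Put $x=1/r$ and $\omega=(\theta,\varphi)$. The metric $x^2g$ extends analytically across $\{x=0\}$, where
\begin{equation}\label{eq:Kerrscri}
x^2g=2(\dd u-a\sin^2\theta\,\dd\varphi)\,\dd x+\dd\omega^2,\qquad \nabla x=\partial_u .
\end{equation}
We use the Kinnersley vectors $l=\partial_r$ and $m=x\hat m$, where
\[
\hat m=\frac{m_\omega+\frac{i}{\sqrt2}a\sin\theta\,\partial_u}{1+iax\cos\theta},\qquad m_\omega=\frac1{\sqrt2}\Big(\partial_\theta+\frac i{\sin\theta}\partial_\varphi\Big).
\]

For small $x$, the function $\uu=u-(1+a^2)x$ is a time function. Hence the future development of $D\in\K$ contains the Kerr region $\mathcal E=\{t\ge0,\ \uu\le u_0\}$ if $u_0$ is negative and large. For $u_1\le u_0-2$, a \emph{hyperboloidal slice} $\Sigma$ is a spacelike smoothing of $\{\min(t,\uu-u_1)=0\}$. It equals the initial slice on a large ball, lies in $\mathcal E$ outside this ball, and equals $\{\uu=u_1\}$ near its boundary sphere $\partial\Sigma\subset\{x=0\}$.

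On functions of spin weight $-2$ on $\Sp$, let $\Lambda$ be the operator equal to $(\ell+2)(\ell-1)$ on harmonics of degree $\ell\ge2$. Let $\mathcal Y\simeq\mathbb C^5$ be the space of harmonics of degree $2$, and $\Pi$ the projection onto it. The harmonic of order $j$ in $\mathcal Y$ has mean value $j/3$ of $\cos\theta$, so
\begin{equation}\label{eq:cos}
\Pi(i\cos\theta\,Y)=\tfrac13\partial_\varphi Y,\qquad Y\in\mathcal Y .
\end{equation}
Let $\mathbb W\simeq\R^{10}$ be the space of Weyl tensors at a point of Minkowski space, and $k_\omega=(1,\omega)$. It is classical \cite{PR} that
\begin{equation}\label{eq:YA}
\mathbb W\to\mathcal Y,\qquad A\mapsto Y_A(\omega):=A(k_\omega,\bar m_\omega,k_\omega,\bar m_\omega)
\end{equation}
is a real-linear bijection.

\subsection{The conformal field equations}
Let $L$, $\Sc$ and $W$ be the Schouten tensor, scalar curvature and Weyl tensor of $\gh$. Put $Z=\nabla\Omega$ and $s=\frac14\Box\Omega+\frac1{24}\Sc\Omega$. Friedrich's equations for $\U=(\gh,\Omega,s,L,d)$ are
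\begin{equation}\label{eq:CFE}
\begin{gathered}
\nabla^2\Omega=s\gh-\Omega L,\qquad \nabla s=-L(Z),\qquad \gh(Z,Z)=2\Omega s,\\
\nabla_aL_{bc}-\nabla_bL_{ac}=Z^ed_{bace},\qquad \nabla^ad_{abce}=0,\qquad W=\Omega d .
\end{gathered}
\end{equation}
Where $\Omega\neq0$ they are equivalent to \eqref{eq:EVE}. With $*$ denoting contractions, they imply \cite{Paetz}
\begin{equation}\label{eq:CWE}
\begin{gathered}
\mathrm{Ric}(\gh)=2L+\tfrac16\Sc\gh,\qquad \Box\Omega=4s-\tfrac16\Sc\Omega,\qquad \Box d=\Omega\,d*d+\tfrac12\Sc d,\\
\Box s=\Omega\langle L,L\rangle-\tfrac16Z\Sc-\tfrac16s\Sc,\qquad \Box L=L*L+\Omega\,d*L+\tfrac16\nabla^2\Sc .
\end{gathered}
\end{equation}

\begin{definition}\label{def:disp}
The data $D\in\K$ are \emph{dispersive} if, for a hyperboloidal slice $\Sigma$, there exist a smooth globally hyperbolic solution $\U$ of \eqref{eq:CFE} and a point $i^+$ with the following properties.
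\begin{enumerate}
\item A continuation of $\Sigma$ through $\{x=0\}$ is a Cauchy surface, and near $\partial\Sigma$ the solution is the conformally extended Kerr metric.
\item At $i^+$ we have $\Omega=0$, $Z=0$ and $s\ne0$. The future development of $\Sigma$ is $J^+(\Sigma)\cap I^-(i^+)$ with the metric $\Omega^{-2}\gh$.
\item The future boundary of this set consists of $i^+$ and a smooth null hypersurface $\scri$ on which $\Omega=0$ and $Z\neq0$, and whose generators join $\partial\Sigma$ to $i^+$.
\end{enumerate}
The compact closure of the future development of $\Sigma$ is denoted by $\mathcal C(\Sigma)$.
\end{definition}

Two slices differ only inside $\mathcal E$, where the extension is explicit, so the definition does not depend on $\Sigma$. We choose the conformal gauge so that $\Omega=x$ on $\mathcal E$ and $s(i^+)=-2$.

The next proposition is Friedrich's stability argument \cite{Fr86}, applied to a general background.

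\begin{proposition}\label{prop:stab}
Let $D\in\K_R$ be dispersive. All $D'\in\K_R$ that are close to $D$ in $\lambda$ and in $C^N(B_{2R})$, for a fixed $N$, are dispersive. The solutions $\U'$ can be defined on a common neighborhood of $\mathcal C(\Sigma)$. They and their points $i^+$ depend continuously on $D'$, and smoothly along smooth families.
\end{proposition}

\begin{proof}
For any choice of gauge source functions, \eqref{eq:CFE} reduces to a quasilinear symmetric hyperbolic system. A solution of the reduced system solves \eqref{eq:CFE} if its data satisfy the conformal constraints; see \cite{Fr85} and \cite[Chapter 13]{VK}. We use the gauge source functions of $\U$, and keep $\Sigma$ and the function $\Omega$ near $\Sigma$ fixed.

Poincar\'e transformations extend smoothly across Minkowskian null infinity. By \eqref{eq:KS}, the metric $\Omega^2g_{\lambda'}$ and its rescaled Weyl tensor therefore extend across $\{x=0\}$, smoothly in $\lambda'$. So $D'$ induces conformal data on the continued slice which are close to those of $\U$. Cauchy stability \cite{Kato} gives $\U'$ on a neighborhood of $\mathcal C(\Sigma)$. Smoothness along a family follows by treating the parameters as additional space variables.

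The zero $i^+$ of $Z$ is nondegenerate, so it persists. At the new zero, the identity $\gh'(Z',Z')=2\Omega's'$ forces $\Omega'=0$, and then the Hessian of $\Omega'$ equals $s'\gh'$. By the Morse lemma near this point, and the implicit function theorem elsewhere, the set $\{\Omega'=0\}$ is a small deformation of $\scri\cup\{i^+\}$. By \eqref{eq:CFE}, it is ruled by null geodesics tangent to $Z'$. It is thus the light cone of the new point, and bounds the development of $\Sigma$.
\end{proof}

The Euclidean data are dispersive, since Minkowski space embeds in the Einstein cylinder. Proposition \ref{prop:stab} therefore proves the first sentence of Theorem \ref{thm:main}.

\subsection{The geometry of null infinity and a Kirchhoff formula}
Choose an orthonormal frame at $i^+$ and parametrize $\scri$ by $\exp_{i^+}(-\varsigma k_\omega)$, $\varsigma>0$. Extend $k=k_\omega$ by parallel transport along the generators, and write $Z=\zeta k$ on $\scri$, with $\zeta>0$.

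\begin{lemma}\label{le:scri}
We have $\zeta=2\varsigma+O(\varsigma^3)$, and the metric induced on $\scri$ is $(\zeta/2)^2\dd\omega^2$. The frame at $i^+$ can be chosen so that the generator labelled $\omega$ meets $\partial\Sigma$ at the point with Kerr angle $\omega$. In this frame, $Z=2k$ on $\partial\Sigma$, and $m_\omega$ is transported to $-\hat m$ modulo $k$.
\end{lemma}

\begin{proof}
On $\scri$ we have $\nabla Z=s\,\mathrm{id}$, so $\partial_\varsigma\zeta=-s$. The expansion of $\zeta$ follows from $s=-2$ and $\nabla s=0$ at $i^+$. For an angular coordinate field $J$ we have $\nabla_JZ=sJ$ and $[J,k]=0$. Hence $J/\zeta$ is parallel modulo $k$, with initial value $-\frac12\partial_\omega k_\omega$. This gives the induced metric.

It follows that the generators map the celestial sphere at $i^+$ conformally onto $\partial\Sigma$, which is the unit sphere by \eqref{eq:Kerrscri}. Every conformal map of $\Sp$ is induced by an element of $O^+(1,3)$, so we can change the frame to make this map the identity. Then $\zeta=2$ on $\partial\Sigma$, and the last claim follows from the description of $J$.
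\end{proof}

The following formula is of Kirchhoff--Sobolev type; compare \cite{KR}. On $\scri$ its amplitude is simply parallel.

\begin{lemma}[Kirchhoff formula]\label{le:Kirch}
Let $A$ be a tensor at $i^+$, extended to $\scri$ by parallel transport along the generators. Every smooth tensor field $\Psi$ of the same type satisfies
\begin{multline*}
\Big|\langle A,\Psi\rangle(i^+)+\frac1\pi\int_{\partial\Sigma}\langle A,\nabla_{\partial_x}\Psi\rangle\,\dd\omega\Big|\\
\lesssim|A|\Big(\|\Box\Psi\|_{L^2(\scri)}+\|\Psi\|_{L^2(\scri)}+\sup_{\partial\Sigma}\big(|\Psi|+|\nabla^{\scri}\Psi|\big)\Big),
\end{multline*}
where $\nabla^{\scri}$ denotes the derivatives tangent to $\scri$.
\end{lemma}

\begin{proof}
Let $\delta(\Omega)$ be the Leray measure on the past cone of $i^+$. Away from $i^+$, \eqref{eq:CFE} and \eqref{eq:CWE} give
\[
\Box\,\delta(\Omega)=2s\Omega\,\delta''(\Omega)+\big(4s-\tfrac16\Sc\Omega\big)\delta'(\Omega)=\tfrac16\Sc\,\delta(\Omega).
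\]
Extend $A$ smoothly to a neighborhood of the cone, using radial parallel transport near $i^+$. Then $\nabla_ZA$ vanishes on $\{\Omega=0\}$, so $\nabla_ZA=\Omega B$ with $B$ smooth. Near $i^+$ this uses the Morse lemma and the Malgrange division theorem. Thus, away from $i^+$,
\[
\Box\big(A\,\delta(\Omega)\big)=A'\delta(\Omega),\qquad A':=\Box A+\tfrac16\Sc A-2B .
\]
To find the contribution of the vertex, take Morse coordinates with $\Omega=-\eta(X,X)$ and $\gh=\eta+O(|X|)$. Testing against $\psi(X/\epsilon)$ and letting $\epsilon\to0$ reduces the computation to the Minkowskian one. We obtain
\[
\Box\big(A\,\delta(\Omega)\big)=-2\pi A\,\delta_{i^+}+A'\delta(\Omega).
\]

Pair this identity with $H(\uu-u_1)\Psi$, where $H$ is the Heaviside function and $H(\uu-u_1)$ is read as the indicator function of $J^+(\Sigma)$. Near $\partial\Sigma$,
\[
\Box(H\Psi)=H\Box\Psi+\delta(\uu-u_1)\big(2\nabla_{\nabla\uu}\Psi+(\Box\uu)\Psi\big)+\delta'(\uu-u_1)\,\gh(\nabla\uu,\nabla\uu)\Psi .
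\]
By \eqref{eq:Kerrscri}, the measure $\delta(\Omega)$ equals $\dd u\,\dd\omega$ there, and $\nabla\uu-\partial_x$ is tangent to $\scri$. So the last two terms contribute $2\int_{\partial\Sigma}\langle A,\nabla_{\partial_x}\Psi\rangle\,\dd\omega$, up to terms containing only $\Psi$ and $\nabla^\scri\Psi$. The integrals over $\scri$ are bounded by the Cauchy--Schwarz inequality, because the density of $\delta(\Omega)$ is $O(|X|^{-1})$, which lies in $L^2(\scri)$.
\end{proof}

\section{Precise decay of the solution}\label{sec:decay}

Throughout this section $D\in\Sf$.

\subsection{The uniform asymptotics}

\begin{proposition}\label{prop:NP}
We have $d(i^+)=0$.
\end{proposition}

\begin{proof}
In a Bondi--Newman--Unti frame, expand $\Psi_0=\Psi_0^0r^{-5}+\Psi_0^1r^{-6}+\cdots$. The Newman--Penrose constants are the five components of degree $2$ of $\Psi_0^1$. We use three known facts. These constants do not depend on the cut of $\scri$ \cite{NP}. When $i^+$ is a regular point, they are, up to nonzero factors, the five complex components of $d(i^+)$; see \cite{NP,FS} and \cite[Section 3]{FK}. They vanish for the Kerr metric \cite{Bai,Backdahl}. It remains to evaluate them on a cut in the Kerr region.
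\end{proof}

In particular, $\T$ does not depend on the choice of the normalized conformal factor. The curvature of $g$, with all indices down, is $\Omega^{-1}d$. Its components in the frame $(\Omega e_\alpha)$ are therefore
\begin{equation}\label{eq:Riem}
\Omega^3\,d(e_\alpha,e_\beta,e_\gamma,e_\delta),\qquad\text{where}\quad d=\T_X+O(|X|^2).
\end{equation}
This is part (iii) of Theorem \ref{thm:main}. Physical points near $i^+$ have $X$ timelike, so $|\T_X|\simeq|X|$ there if $D\in\Sf_*$.

\subsection{Estimates along timelike geodesics}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(i)}]
Choose $\Sigma$ to contain the point where the geodesic meets the initial slice. The geodesic is a causal curve in the compact set $\mathcal C(\Sigma)$. It has finite length for the auxiliary metric, that is, $\int|E_0|\,\dd\tau<+\infty$, and it has an endpoint $q\in\scri\cup\{i^+\}$. Under $\Omega\to\Xi\Omega$, the function $s$ on $\scri$ becomes $\Xi^{-1}s+\Xi^{-2}Z\Xi$. So we may assume $s(q)\ne0$, and we work near $q$.

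\smallskip
\textbf{Step 1.} A convergent frame. For a $g$-parallel vector $E$ along the geodesic, put
\[
e=\Omega^{-1}E,\qquad \beta=\frac{\gh(e,Z)}{\Omega s},\qquad f=e-\beta Z .
\]
Since $\gh(Z,Z)=2\Omega s$, the vector $f$ is the reflection of $e$ in $Z^\perp$. The conformal change of connection gives $\nabla_{E_0}e=\Omega^{-1}\big(\gh(e,Z)E_0-\gh(e,E_0)Z\big)$. Together with \eqref{eq:CFE}, this yields
\begin{equation}\label{eq:tractor}
\begin{aligned}
\frac{\dd\beta}{\dd\tau}&=-\Omega^{-1}\gh(e,E_0)-s^{-1}L(E_0,f),\\
\nabla_{E_0}f&=s^{-1}\big(L(E_0,f)Z-\gh(f,Z)L(E_0)\big).
\end{aligned}
\end{equation}
The second equation is a form of the tractor connection \cite{BEG}, and it is regular at $q$. By Gr\"onwall's inequality, the reflected frame $(f_\alpha)$ converges to an orthonormal frame at $q$.

\smallskip
\textbf{Step 2.} The endpoint. For $E=E_0$, the first equation in \eqref{eq:tractor} gives $\beta_0=\tau+O(1)$. We also have
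\[
\frac{\dd}{\dd\tau}\Omega^{-1}=-s\beta_0,\qquad \gh(f_0,Z)=-\Omega s\beta_0 .
\]
As $\Omega\to0$ at $q$, the proper time must tend to $+\infty$. Then $\Omega^{-1}\sim-s(q)\tau^2/2$ and $\gh(f_0,Z)\sim2/\tau$. The limit of $f_0$ is timelike, so it is not orthogonal to a nonzero null vector. Hence $Z(q)=0$, that is, $q=i^+$ and $\Omega\sim\tau^{-2}$.

\smallskip
\textbf{Step 3.} Conclusion. Put $V=-\lim f_0$. We have
\[
\gh(\tau Z/2,\tau Z/2)\to-1,\qquad \gh(\tau Z/2,-f_0)\to-1 .
\]
Therefore $\tau Z/2\to V$. Since $Z=-2X+O(|X|^2)$, we get $\tau X\to-V$, and $V$ is future directed. The reflection in $Z^\perp$ converges to the reflection in $V^\perp$. So $\Omega^{-1}E_\alpha$ converges to an orthonormal frame $(e_\alpha)$ with $e_0=V$. The claim follows from \eqref{eq:Riem}.
\end{proof}

\subsection{Estimates along null infinity}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(ii)}]
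A Bondi frame consists of a conformal factor $\Xi\Omega$ for which $\scri$ carries a unit round metric, and a retarded time $u$ with $n(u)=1$, where $n=\Xi^{-1}Z$. As in Lemma \ref{le:scri}, choose the frame at $i^+$ so that this round metric is $\dd\omega^2$. Then
\[
\Xi=2/\zeta,\qquad n=\tfrac12\zeta^2k=-\tfrac12\zeta^2\partial_\varsigma,\qquad u=\frac1{2\varsigma}+\text{a smooth function of }(\varsigma,\omega).
\]
The null frame of $\Xi^2\gh$ adapted to the cuts is $(\frac12\zeta^2k,\frac12\underline k,\frac12\zeta m')$. Here $(k,\underline k,m')$ is a null frame of $\gh$ which converges as $\varsigma\to0$, and $m'\to m_\omega$. The rescaled Weyl tensor of $\Xi^2\gh$ is $\Xi d$. Using $d=-\varsigma\T_{k_\omega}+O(\varsigma^2)$, we obtain
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Psi_4^0=\tfrac18\zeta^5d(k,\bar m',k,\bar m')=u^{-6}\big(\mathfrak c(\omega)+o(1)\big),\\
\Psi_3^0=O(\zeta^4|d|)=O(u^{-5}),\qquad \Psi_2^0=O(\zeta^3|d|)=O(u^{-4}).
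\end{gathered}
\end{equation}

Finally, $\mathfrak c\equiv0$ implies $\T=0$. Indeed, by $\nabla^ad_{abce}=0$, the tensor $\T$ corresponds to a spinor $\T_{ABCDEE'}$ that is symmetric in its five unprimed indices. The function $\mathfrak c$ is a multiple of its contraction with $\iota^A\iota^B\iota^C\iota^D\iota^E\bar\iota^{E'}$, where $k_\omega=\iota\bar\iota$. This polynomial in $(\iota,\bar\iota)$ determines the spinor.
\end{proof}

\section{Genericity of the sharp decay rates}\label{sec:generic}

The set $\Sf_*$ is open, by Proposition \ref{prop:stab} and the compactness of the set of causal directions. It remains to prove Theorem \ref{thm:codim}.

Fix $D\in\Sf$, a hyperboloidal slice $\Sigma$, and the frame at $i^+$ given by Lemma \ref{le:scri}. Let $\mu>0$ be small. Constants may depend on $D$ and $\Sigma$, but not on $\mu$. For a field $F$ that vanishes for $x\ge C\mu$, we write
\begin{itemize}
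\item $F=O_*(\mu^p)$ if $|\partial_x^j\partial_{u,\omega}^\alpha F|\lesssim\mu^{p-j}$ on $\{x\geq0,\ |\uu-u_1|\le1\}$ for all $j,\alpha$;
\item $F=O_\Sigma(\mu^p)$ if every spacetime derivative of $F$ of order $j$ is $O(\mu^{p-j})$ on $\Sigma$.
\end{itemize}
For the second notation, the support condition is required only of the derivatives restricted to $\Sigma$. The first property implies the second, and the second implies
\begin{equation}\label{eq:layer}
\|\nabla^{\le j}F\|_{L^2(\Sigma)}\lesssim\mu^{p-j+\frac12}.
\end{equation}

\subsection{An outgoing wave on the Kerr region}
Consider the Teukolsky equation \cite{Teuk} of spin $-2$ for an unknown $\Phi$, in the Kinnersley frame. In outgoing coordinates, with $\Phi=x^{-3}\Theta$, it reads $\mathcal O_{M,a}\Theta=0$, where
\begin{equation}\label{eq:Teuk}
\begin{aligned}
\mathcal O_{M,a}={}&2\partial_u\partial_x+x^2\partial_x^2-2x\partial_x-\Lambda-2Mx(x^2\partial_x^2-3x\partial_x+3)\\
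&+2a(x^2\partial_x-3x)\partial_\varphi+2a(\partial_\varphi+2i\cos\theta)\partial_u\\
&+a^2\big(\sin^2\theta\,\partial_u^2+2(x^2\partial_x-3x)\partial_u+x^2(x^2\partial_x^2-4x\partial_x+6)\big).
\end{aligned}
\end{equation}
This is a wave operator for the conformal class of $\gh$, and it is regular across $\{x=0\}$.

\begin{lemma}\label{le:pulse}
For small $\mu$ and $Y\in\mathcal Y$ with $|Y|\le1$, there is a solution $\Theta_\mu$ of $\mathcal O_{M,a}\Theta_\mu=0$ near $\mathcal E$, linear in $Y$ and smooth up to $x=0$, with the following properties.
\begin{enumerate}
\item It is supported in $\{\mu u\ge-3,\ x\le C\mu\}$. On the initial slice it is supported in $\{2b\le\mu|y|\le(2b)^{-1}\}$, for a fixed $b>0$.
\item We have $\Theta_\mu=O_*(\mu)$ and $\partial_x^6\Theta_\mu=360\,M\mu^{-5}Y+O(\mu^{-4})$ on $\partial\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variables $\tilde u=\mu u$ and $\tilde x=x/\mu$, the operator becomes $\mathcal O_{\mu M,\mu a}$. Put $\tilde v=\tilde u+2/\tilde x$.

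\smallskip
\textbf{Step 1.} Construction. Fix $Q\in C_c^\infty((-2,-1))$ with $\int Q=1$. The function
\[
\Theta^{\rm out}=\big(\tfrac23Q''''+\tfrac43\tilde xQ'''+2\tilde x^2Q''+2\tilde x^3Q'+\tilde x^4Q\big)(\tilde u)\,Y(\omega)
\]
solves $\mathcal O_{0,0}\Theta^{\rm out}=0$. Fix $\delta>0$ with $(1-2\delta)/(1+2\delta)>|\mathbf v|$. Let $\chi(\tilde v)$ be smooth, equal to $0$ for $\tilde v\le\delta$ and to $1$ for $\tilde v\ge2\delta$. Define $\Theta^\mu$ as the retarded solution of
\[
\mathcal O_{\mu M,\mu a}\Theta^\mu=F:=\mathcal O_{0,0}(\chi\Theta^{\rm out}).
\]
The source is supported in $\{-2\le\tilde u\le-1,\ \delta\le\tilde v\le2\delta\}$. For $\mu=0$, the causal future of this set within $\{\tilde x\ge0,\ \tilde u\le\delta/2\}$ is compact, and $\tilde x\le4/\delta$ on it. The coefficients are smooth near it, jointly in $\mu$. Hence, for small $\mu\ge0$, the solution exists for $\tilde u\le\delta/4$, is jointly smooth in $\mu$ and up to $\tilde x=0$, and is supported in $\{\tilde u\ge-3,\ \tilde v\ge\delta/2\}$. Also $\Theta^0=\chi\Theta^{\rm out}$.

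As $\mu\to0$, the rescaled initial slice converges to a hyperplane of slope $|\mathbf v|$ through the origin. By the choice of $\delta$, the support of $F$ lies strictly in its past. So $\Theta_\mu(u,x,\omega):=\Theta^\mu(\mu u,x/\mu,\omega)$ solves the homogeneous equation near $\mathcal E$, and (i) holds.

\smallskip
\textbf{Step 2.} The scattered part. Let $\Theta^1=\partial_\mu\Theta^\mu|_{\mu=0}$. Since $\Theta^0=0$ for $\tilde u>-1$,
\begin{equation}\label{eq:Thetaexp}
\Theta_\mu=\mu\,\Theta^1(0,x/\mu,\omega)+O_*(\mu^2).
\end{equation}
The function $\Theta^1$ is the retarded solution of the flat equation whose source comes from the terms of \eqref{eq:Teuk} linear in $(M,a)$, applied to $\Theta^0$. Therefore it vanishes for $\tilde u\le-2$ and contains only harmonics of degrees $2$ and $3$. Let $\Theta_n^1(\tilde u,\omega)$ be its Taylor coefficients in $\tilde x$ at $\tilde x=0$. The coefficients of $\tilde x^4$ and $\tilde x^5$ in its equation are
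\begin{align}
10\,\partial_{\tilde u}\Theta^1_5+(4-\Lambda)\Theta_4^1+2aQ'(\partial_\varphi+2i\cos\theta)Y&=0,\label{eq:rec5}\\
12\,\partial_{\tilde u}\Theta^1_6+(10-\Lambda)\Theta_5^1-6MQY+2aQ\,\partial_\varphi Y&=0.\label{eq:rec6}
\end{align}
Apply $\Pi$ to \eqref{eq:rec5}. Since $\Lambda=4$ in degree $2$, \eqref{eq:cos} gives $\Pi\Theta_5^1=-\frac a3Q\,\partial_\varphi Y$. Since $\Lambda=10$ in degree $3$, we get $(10-\Lambda)\Theta_5^1=-2aQ\,\partial_\varphi Y$. The terms with $a$ thus cancel in \eqref{eq:rec6}, and
\[
\partial_{\tilde u}\Theta_6^1=\tfrac12MQY,\qquad \Theta_6^1(0,\omega)=\tfrac12MY .
\]
Together with \eqref{eq:Thetaexp}, this proves (ii).
\end{proof}

We next use the reconstruction theorem of Chrzanowski, Kegeles--Cohen and Wald \cite{Chrz,KC,Wald}, in the following form. Let $\varrho=-1/(r-ia\cos\theta)$. If $\Phi$ solves the Teukolsky equation of spin $-2$, then
\begin{equation}\label{eq:Hertz}
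h=\Real\big\{l\otimes l\,\mathcal A_1\Phi+l\odot m\,\mathcal A_2\Phi+m\otimes m\,(\partial_r-\varrho)(\partial_r+3\varrho)\Phi\big\}
\end{equation}
solves the linearized vacuum equations on Kerr. Here indices are lowered with $g$. The operators $\mathcal A_1,\mathcal A_2$ are explicit sums of products of two first-order factors. Each factor is $x$ times a combination of $1$, $x\partial_x$, $\partial_u$ and angular derivatives, with coefficients smooth up to $x=0$. Moreover, the linearized curvature component $\dot\Psi_0$ of $h$ is a constant multiple of $\partial_r^4\bar\Phi$; see also \cite{Ori}.

We write solutions of the linearization of \eqref{eq:CFE} as $\dot\U=(\gamma,\dot\Omega,\dot s,\dot L,\phi)$, where $\gamma$ and $\phi$ are the variations of $\gh$ and $d$. Let $h$ be given by \eqref{eq:Hertz} with $\Phi=x^{-3}\Theta_\mu$, and let $\dot\U^h$ be the linearized solution determined by $\gamma=x^2h$ and $\dot\Omega=0$.

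\begin{lemma}\label{le:metric}
The field $\dot\U^h$ is smooth up to $x=0$, and
\[
\gamma=O_*(1),\qquad \dot s=O_*(\mu^{-1}),\qquad \dot L=O_*(\mu^{-2}),\qquad \phi=O_*(\mu^{-3}).
\]
With $\mathbf e=(\dd x\wedge\hat m)\otimes(\dd x\wedge\hat m)$, we have
\begin{equation}\label{eq:phimain}
\partial_x^2\phi=-180\,M\mu^{-5}\Real(Y\mathbf e)+O(\mu^{-4})\qquad\text{on }\partial\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
A direct computation shows that
\[
(\partial_r-\varrho)(\partial_r+3\varrho)(x^{-3}\Theta)=x\partial_x^2\Theta-2\partial_x\Theta+b_1x\partial_x\Theta+b_2\Theta,
\]
with $b_1,b_2$ smooth. The one-forms $g(l,\cdot)$ and $x\,g(m,\cdot)=\gh(\hat m,\cdot)$ are smooth up to $x=0$. Hence $\gamma$ is smooth, and
\[
\gamma=\Real\big\{(x\partial_x^2\Theta_\mu-2\partial_x\Theta_\mu)\,\hat m\otimes\hat m\big\}+O_*(\mu).
\]
This gives the bounds for $\gamma$, $\dot s$ and $\dot L$. In the linearized Riemann tensor of $\gh$, only the terms with two $x$-derivatives of the main part of $\gamma$ are larger than $O_*(\mu^{-1})$. We have $\partial_x^2(x\partial_x^2-2\partial_x)=x\partial_x^4$, and $\mathbf e$ is trace-free up to $O(x^2)$. Therefore
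\begin{equation}\label{eq:Wdot}
\dot W=-\tfrac12\Real\big\{x\,\partial_x^4\Theta_\mu\,\mathbf e\big\}+O_*(\mu^{-1}).
\end{equation}

We claim that $\dot W=0$ at $x=0$. Linearize the identity $\Omega\nabla^aW_{abce}=Z^aW_{abce}$ and use $W=O(x)$. This gives $Z^a\dot W_{abce}=0$ at $x=0$. A Weyl tensor with this property is determined by its component $\dot W(\partial_x,\hat m,\partial_x,\hat m)$. Up to $O(x)$, this component equals $r^4\dot\Psi_0$, which is a multiple of $r^4\partial_r^4\bar\Phi=x\partial_x^4\bar\Theta_\mu$. The claim follows.

So $\phi=\dot W/x$ is smooth. The remainder in \eqref{eq:Wdot} also vanishes at $x=0$, and dividing it by $x$ costs one $x$-derivative. Thus
\[
\phi=-\tfrac12\Real\big\{\partial_x^4\Theta_\mu\,\mathbf e\big\}+O_*(\mu^{-2}),
\]
and Lemma \ref{le:pulse} (ii) completes the proof.
\end{proof}

\subsection{A family of initial data}
Let $\dot D[Y]$ be the linearized data induced by $h$ on the initial slice, extended by zero. They solve the linearized constraints. The next lemma is a variant of the gluing of Corvino--Schoen \cite{CS} and Chru\'sciel--Delay \cite{CD03}. We follow the method of Mao--Oh--Tao \cite{MOT}.

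\begin{lemma}\label{le:family}
For small $\mu$ there is a smooth family $D_Y\in\K_{1/(b\mu)}$, defined for $Y$ near $0\in\mathcal Y$, such that $D_0=D$ and $D_Y=D$ on $B_{b/\mu}$. Its derivative at $0$ is $\dot D[\cdot]$, and the derivative of its Kerr parameters at $0$ vanishes.
\end{lemma}

\begin{proof}
Rescale by $\mu$, and let $\mathcal A=\{b<|y|<b^{-1}\}$. Near $\mathcal A$, the data $D$ are the Kerr data $K_{\lambda_0}$ with $\lambda_0=(\mu M,\mu\mathbf a,\mathbf v,\mu\mathbf c)$. Let $\mathcal P$ be the constraint map, $\mathcal P_0'$ its linearization at the Euclidean data, and $\mathcal N$ the ten-dimensional kernel of the adjoint of $\mathcal P_0'$.

By \cite[Lemma 2.2]{MOT}, there is a linear operator $\mathcal B$ that preserves the property of being supported in $\overline{\mathcal A}$ and satisfies $\mathcal P_0'\mathcal Bf=f$ for $f\perp\mathcal N$. Both $\mathcal B$ and $[\mathcal B,\partial_y]$ are bounded from $H^j_0(\mathcal A)$ to $H^{j+2}\times H^{j+1}$, for every $j$. The lemma is stated for a dyadic annulus, and extends to $\mathcal A$ by covering it with a finite chain of these.

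Let $\chi_1$ be a radial cutoff, equal to $0$ near $\overline B_b$ and to $1$ near $\{|y|\ge b^{-1}\}$. We look for
\[
D_Y=D+\dot D[Y]+\chi_1(K_\lambda-K_{\lambda_0})+\mathcal Bf,\qquad f\in H_0^2(\mathcal A)\cap\mathcal N^\perp .
\]
Then $\mathcal P(D_Y)\in H_0^2(\mathcal A)$ depends smoothly on $(Y,f,\lambda)$. Consider its derivative in $(f,\lambda)$ at $(0,0,\lambda_0)$, with the derivatives in $(\mathbf a,\mathbf v,\mathbf c)$ divided by $\mu M$. By \eqref{eq:KS}, as $\mu\to0$ this operator converges in norm to
\[
(f,\dot\lambda)\mapsto f+\mathcal P_0'(\chi_1z_{\dot\lambda}).
\]
Here $z_{\dot\lambda}$ are the linearized data, on Minkowski space, of the derivative of $M\kappa_{\mathbf a,\mathbf v,\mathbf c}$ at $(1,0,\mathbf v,0)$ in the direction $\dot\lambda$.

The pairings of $\mathcal P_0'(\chi_1z_{\dot\lambda})$ with $\mathcal N$ are the ten linear charges of $z_{\dot\lambda}$. These are the variations of the momentum and angular momentum of a spinning particle with parameters $\lambda$, and they determine $\dot\lambda$. So the limiting operator is invertible. For small $\mu$, the implicit function theorem gives a smooth map $Y\mapsto(f,\lambda)$ with $\mathcal P(D_Y)=0$. Its derivative at $0$ vanishes, because $\dot D[Y]$ solves the linearized constraints.

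Finally, differentiate the equation in $y$. By the commutator bound, the highest derivatives of $f$ solve a linear equation whose operator is a small perturbation of the identity, and whose source contains only lower derivatives. The smallness needed does not depend on the order. By induction, $D_Y$ is jointly smooth in $(Y,y)$; this is the persistence of regularity argument of \cite{MOT}.
\end{proof}

\subsection{The first variation of the tail tensor}
Choose a hyperboloidal slice $\Sigma_\mu$ that equals the initial slice on $B_{2/(b\mu)}$ and leaves it only in $\{\mu u<-4\}$. For small $Y$, Proposition \ref{prop:stab} gives $D_Y\in\Sf$ and a smooth family of solutions $\U_Y$ near $\mathcal C(\Sigma_\mu)$. Let $\T^Y$ be the components of $\nabla d$ at the point $i^+(Y)$, in the orthonormal frame obtained by the Gram--Schmidt process from a fixed smooth frame. We take the fixed frame to agree at $i^+$ with that of Lemma \ref{le:scri}. Up to a positive factor, $\T^Y$ is the tail tensor of $D_Y$.

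\begin{proposition}\label{prop:var}
The gauge of the family $\U_Y$ can be chosen so that the derivative $\dot\T[Y]$ of $\T^Y$ at $0$ satisfies
\begin{equation}\label{eq:var}
\langle A,\dot\T_V[Y]\rangle=c_*M\mu^{-5}\int_{\Sp}\gh(V,k_\omega)\Real\big(Y\,\overline{Y_A}\big)\,\dd\omega+O\big(\mu^{-\frac92}|A||V||Y|\big)
\end{equation}
for all $A\in\mathbb W$, $V\in T_{i^+}$ and $Y\in\mathcal Y$. Here $c_*\neq0$ is a numerical constant.
\end{proposition}

\begin{proof}
We may assume $|A|,|V|,|Y|\le1$. Let $\dot\U$ be the derivative of the family in the direction $Y$.

\smallskip
\textbf{Step 1.} The linearized wave system. A vector field $\xi$ and a conformal rescaling $e^{\vartheta}$ generate the \emph{gauge term}
\begin{equation}\label{eq:gaugeterm}
\big(\mathcal L_\xi\gh+2\vartheta\gh,\ \ \xi\Omega+\vartheta\Omega,\ \ \xi s-\vartheta s+Z\vartheta,\ \ \mathcal L_\xi L-\nabla^2\vartheta,\ \ \mathcal L_\xi d+\vartheta d\big).
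\end{equation}
Adding to $\dot\U$ a smooth gauge term that is linear in $Y$ amounts to changing the gauge of the family. We can impose
\begin{equation}\label{eq:gauge}
G(\gamma):=\operatorname{div}\big(\gamma-\tfrac12(\operatorname{tr}\gamma)\gh\big)=0,\qquad \dot\Sc=0,
\end{equation}
by solving the wave system
\begin{equation}\label{eq:gaugeeq}
\Box\xi+\mathrm{Ric}(\xi)-2\nabla\vartheta=-G(\gamma),\qquad 6\Box\vartheta+2\Sc\vartheta-\xi\Sc=\dot\Sc .
\end{equation}
Under \eqref{eq:gauge}, the linearization of \eqref{eq:CWE} has the form
\begin{equation}\label{eq:linwave}
\begin{aligned}
\Box\gamma&=\mathcal F(\gamma,\dot L),\\
\Box(\dot\Omega,\dot s,\dot L)&=\mathcal F(\nabla^{\le2}\gamma,\nabla^{\le1}\dot\Omega,\dot s,\dot L,\phi),\\
\Box\phi&=\mathcal F(\nabla^{\le2}\gamma,\dot\Omega,\phi).
\end{aligned}
\end{equation}
Each $\mathcal F$ is linear, with smooth coefficients that depend only on $\U$. After adjoining $\nabla\gamma$ to the unknowns, this is a standard linear wave system.

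\smallskip
\textbf{Step 2.} Identification of $\dot\U$ near $\Sigma$. Let $\mathcal R$ be the part of $\mathcal C(\Sigma_\mu)$ in the past of a slice slightly later than $\Sigma$. By Lemma \ref{le:pulse} (i), the field $\dot\U^h$ extends by zero to a smooth linearized solution on $\mathcal R$.

By Lemma \ref{le:family}, $\dot\U$ and $\dot\U^h$ induce the same linearized vacuum data on $\Sigma_\mu$. Near $\partial\Sigma_\mu$, the field $\dot\U^h$ vanishes and $\dot\U$ is a gauge term, since the Kerr parameters are stationary at $Y=0$. By local uniqueness for the linearized vacuum equations, $\dot\U-\dot\U^h$ is a gauge term near $\Sigma_\mu$. Subtract an extension of this term, and solve \eqref{eq:gaugeeq} for the difference with zero data on $\Sigma_\mu$. The result solves \eqref{eq:linwave} with zero data, so it vanishes on $\mathcal R$. After a change of gauge, we therefore have $\dot\U=\dot\U^h$ on $\mathcal R$.

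Now impose \eqref{eq:gauge} on $\mathcal C(\Sigma)$, by solving \eqref{eq:gaugeeq} with zero Cauchy data on $\Sigma$. By Lemma \ref{le:metric}, the sources are $O_\Sigma(\mu^{-1})$ and $O_\Sigma(\mu^{-2})$. Computing the transversal derivatives from the equations, we find $\xi=O_\Sigma(\mu)$ and $\vartheta=O_\Sigma(1)$. By \eqref{eq:gaugeterm}, in this final gauge,
\begin{equation}\label{eq:data}
\gamma=O_\Sigma(1),\qquad (\dot\Omega,\dot s,\dot L)=O_\Sigma(\mu^{-2}),\qquad \phi=\phi^h+O_\Sigma(1),
\end{equation}
where $\phi^h=O_*(\mu^{-3})$ is the field in Lemma \ref{le:metric}.

\smallskip
\textbf{Step 3.} The energy estimate. Extend the Cauchy data \eqref{eq:data} across $\partial\Sigma$ by a Seeley extension operator, and solve \eqref{eq:linwave} on a fixed neighborhood of $\mathcal C(\Sigma)$. By finite speed of propagation, this does not change the solution on $\mathcal C(\Sigma)$. On the leaves of a fixed spacelike foliation, put
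\[
\mathbf E=\|\nabla^{\le4}\gamma\|_{L^2}+\|\nabla^{\le3}(\dot\Omega,\dot s,\dot L)\|_{L^2}+\|\nabla^{\le2}\phi\|_{L^2}.
\]
By \eqref{eq:linwave}, the energy $\mathbf E$ controls $\nabla^{\le3}\Box\gamma$, $\nabla^{\le2}\Box(\dot\Omega,\dot s,\dot L)$ and $\nabla^{\le1}\Box\phi$ in $L^2$. The standard energy estimate, Gr\"onwall's inequality, \eqref{eq:layer} and \eqref{eq:data} give
\begin{equation}\label{eq:energy}
\sup\mathbf E\lesssim\mu^{-\frac92}.
\end{equation}
The Sobolev inequality then yields
\begin{equation}\label{eq:point}
\big(|\gamma|+|\nabla\dot\Omega|\big)(i^+)\lesssim\mu^{-\frac92}.
\end{equation}
By the last equation in \eqref{eq:linwave}, the tensor $\Box\nabla\phi$ is linear in $\nabla^{\le3}\gamma$, $\nabla^{\le1}\dot\Omega$ and $\nabla^{\le1}\phi$. The spacetime $H^1$ norms of these fields are bounded by \eqref{eq:energy}. The trace theorem on the Lipschitz hypersurface $\scri\cup\{i^+\}$ gives
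\begin{equation}\label{eq:trace}
\|\Box\nabla\phi\|_{L^2(\scri)}+\|\nabla\phi\|_{L^2(\scri)}\lesssim\mu^{-\frac92}.
\end{equation}

\smallskip
\textbf{Step 4.} Conclusion. Apply Lemma \ref{le:Kirch} to $\Psi=\nabla\phi$ and the tensor $V\otimes A$. By \eqref{eq:data}, both $\Psi$ and $\nabla^\scri\Psi$ are $O(\mu^{-4})$ on $\partial\Sigma$, because their main parts contain at most one $x$-derivative of $\phi^h$. For the same reason,
\[
\nabla_{\partial_x}\Psi=\dd x\otimes\partial_x^2\phi^h+O(\mu^{-4})\qquad\text{on }\partial\Sigma .
\]
By Lemma \ref{le:scri}, the parallel transports of $V$ and $A$ satisfy, on $\partial\Sigma$,
\[
\dd x(V)=\gh(V,Z)=2\gh(V,k_\omega),\qquad \langle A,\mathbf e\rangle=4A(Z,\hat m,Z,\hat m)=16\,\overline{Y_A}.
\]
Using \eqref{eq:phimain} and \eqref{eq:trace}, we conclude that $\langle A,\nabla_V\phi\rangle(i^+)$ equals the right-hand side of \eqref{eq:var}.

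It remains to compare $\dot\T$ with $\nabla\phi(i^+)$. The variation of the connection does not contribute, since $d(i^+)=0$. The displacement of $i^+$ is $\frac12\nabla\dot\Omega(i^+)$, and the variation of the frame is $O(|\gamma|+|\nabla\dot\Omega|)$. Both multiply fixed background tensors. By \eqref{eq:point}, they contribute $O(\mu^{-9/2})$.
\end{proof}

\subsection{The set $\Sf_*$ is dense in $\Sf$}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
Up to a factor, every nonzero causal vector has components $V=(1,\mathbf w)$ with $|\mathbf w|\le1$. Define
\[
\mathcal G(Y,\mathbf w)=\T^Y_{(1,\mathbf w)}\in\mathbb W .
\]
Then $D_Y\notin\Sf_*$ if and only if $\mathcal G(Y,\mathbf w)=0$ for some $|\mathbf w|\le1$.

Given $Y\in\mathcal Y$, use \eqref{eq:YA} to choose $A$ with $Y_A=Y$. The weight $-\gh(V,k_\omega)=1-\mathbf w\cdot\omega$ is nonnegative and vanishes at no more than one point. By compactness, there is $c>0$ such that
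\[
\int_{\Sp}(1-\mathbf w\cdot\omega)|Y(\omega)|^2\,\dd\omega\ge c|Y|^2\qquad\text{for all }Y\in\mathcal Y,\ |\mathbf w|\le1 .
\]
Since $M>0$, Proposition \ref{prop:var} shows that, for small $\mu$, the map $\partial_Y\mathcal G(0,\mathbf w):\mathcal Y\to\mathbb W$ is injective for all $|\mathbf w|\le1$. Both spaces have real dimension $10$, so it is invertible.

Fix such a $\mu$, with $b/\mu>R_0$. For some $\epsilon>0$, the derivative $\partial_Y\mathcal G$ remains invertible on $\{|Y|<\epsilon,\ |\mathbf w|<1+\epsilon\}$. There the zero set of $\mathcal G$ is empty or a submanifold of dimension $3$. Its projection to $\mathcal Y\simeq\R^{10}$ has Hausdorff dimension at most $3$ and contains all exceptional parameters. This proves Theorem \ref{thm:codim}.
\end{proof}

In particular, $D$ is a limit in some $\K_R$ of data in $\Sf_*$. Hence $\Sf_*$ is dense, and the proof of Theorem \ref{thm:main} is complete.

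\section{Proof of Theorem \ref{thm:mass}}\label{sec:mass}

Let $\sigma$ be the asymptotic shear in the given Bondi frame. We use the standard relations on $\scri$ \cite{PR}, normalized so that
\[
\Psi_4^0=-\partial_u^2\bar\sigma,\qquad \Psi_3^0=-\eth\,\partial_u\bar\sigma,
\]
and
\[
M_B=-\frac1{4\pi}\int_{\Sp}\Real\big(\Psi_2^0+\sigma\,\partial_u\bar\sigma\big)\,\dd\omega,\qquad \frac{\dd M_B}{\dd u}=-\frac1{4\pi}\int_{\Sp}|\partial_u\sigma|^2\,\dd\omega .
\]
The operator $\eth$ is bounded below on functions of spin weight $-2$. Hence \eqref{eq:Psi} gives $\|\partial_u\sigma\|_{L^2(\Sp)}\lesssim u^{-5}$. It follows that $\sigma$ is bounded in $L^2(\Sp)$ and that $M_B(u)\to0$.

Integrating from $u=+\infty$ and using \eqref{eq:Psi} again, we obtain
\[
\partial_u\bar\sigma=\int_u^{+\infty}\Psi_4^0\,\dd u'=\tfrac15u^{-5}\big(\mathfrak c+o(1)\big)\qquad\text{in }L^2(\Sp).
\]
Therefore
\[
M_B(u)=\frac1{4\pi}\int_u^{+\infty}\|\partial_u\sigma\|^2_{L^2(\Sp)}\,\dd u'=\frac{u^{-9}}{900\pi}\Big(\int_{\Sp}|\mathfrak c|^2\,\dd\omega+o(1)\Big).
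\]
For $D\in\Sf_*$ we have $\mathfrak c\not\equiv0$ by Theorem \ref{thm:main}, so the limit is positive. \qed

\end{document}
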